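\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{exploration}[theorem]{Exploration}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nto}{\nrightarrow}
\newcommand{\supp}{\operatorname{supp}}

\title{Spatial SIR epidemic:\\ directed gluing and extinction at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
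We prove that the SIR epidemic on $\Z^d$ dies out at its critical infection rate. This holds in every dimension $d\ge2$, for symmetric finite range contacts, and for an arbitrary law of the infectious period. More generally, the survival probability is a continuous function of the law of the infectivity.

The individuals who are ever infected form a cluster in a dependent, directed percolation model. The Kozma--Nitzan inequality, which recently settled the corresponding question for Bernoulli percolation, is false for directed graphs. We show that independent percolation on every finite directed graph satisfies instead
\[
\p(S\nto T)\le \p(S\nto A)^{\lambda/13},\qquad \lambda=\min_{a\in A}\p(a\to T\mid S\nto T).
\]
The proof represents the cluster as the first hitting time of a random field, as Clancy, Konarovskyi and Limic (2024) did for block models, and follows one real-valued function along a monotone curve.
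\end{abstract}

\tableofcontents

\section{Introduction}

The susceptible--infected--removed (SIR) epidemic is a standard model for the spatial spread of a disease that confers immunity \cite{Mollison,Kuulasmaa}. One individual lives at each site of $\Z^d$. An infected individual contacts nearby individuals at a rate proportional to $\beta$ during a random infectious period, and is then removed for good. If $d\ge2$, there is a critical rate $\beta_c$ such that a single case can cause an infinite outbreak when $\beta>\beta_c$, and cannot when $\beta<\beta_c$.

A basic question is what happens at $\beta=\beta_c$. For the epidemic without immunity, that is, for the contact process, Bezuidenhout and Grimmett \cite{BG} proved extinction. Their argument uses the fact that the future of the process takes place in unexplored space-time. An SIR epidemic has to pass around the individuals it has already removed, so it faces the same obstacle as ordinary percolation. Indeed, if the infectious period is constant then the outbreak is a bond percolation cluster, and the question becomes whether $\theta(p_c)=0$.

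Kozma and Nitzan \cite{KN} reduced the latter problem to a gluing inequality for percolation on finite undirected graphs,
\begin{equation}\label{E:KN}
\p(o\leftrightarrow z)\ge \p(o\leftrightarrow A)\,\min_{a\in A}\p(a\leftrightarrow z),
\end{equation}
whose essential feature is that nothing depends on the size of $A$. The problem was solved along these lines in 2026 \cite{Lean,OpenAI,BR,Gouere}. This does not cover epidemics with random infectious periods, including the usual Markovian one. There the infection graph is directed, and the edges leaving an individual are dependent. Moreover, the directed analogue of \eqref{E:KN} already fails on four vertices (see Section \ref{S:comments}). To our knowledge, extinction of the critical Markovian nearest-neighbour epidemic has remained open for $d\ge3$.

In this paper we settle the question for all $d\ge2$ and all laws of the infectious period. The main step is a gluing inequality that holds on every directed graph. Its proof can be phrased in a language developed by Clancy, Konarovskyi and Limic \cite{CKL} for the stochastic block model. They place exponential clocks on several time-lines, recover the connected components from the first hitting times of a random field, and reduce the resulting multi-dimensional problem to a one-dimensional one along a curve with non-decreasing coordinates. We give each vertex its own time-line, and drop the symmetry of the connection rates. The level to be hit then becomes a vector parameter in which the law of the cluster can be differentiated. We find a function of this parameter that cannot become negative along a monotone curve, and its non-negativity gives the gluing inequality.

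\section{Model and Results}

\subsection{Graphical models}

In \emph{directed percolation} on a finite set $V$, each ordered pair $(v,w)$ of distinct vertices is open with some probability $p(v,w)\in[0,1]$, independently of all other pairs. We write $S\to T$ if an open directed path, possibly of length zero, leads from a vertex of $S$ to a vertex of $T$. The \emph{cluster} of $S$ is $C(S)=\{v:S\to v\}$.

To define the epidemic, fix $d\ge2$ and a finitely supported kernel $J:\Z^d\to[0,\infty)$. We assume that $J(0)=0$, that $J(e_1)>0$, and that $J$ is invariant under permutations and sign changes of the coordinates. Let $\Lambda_n=[-n,n]^d\cap\Z^d$, and fix an integer $\ell$ with $\supp J\subset\Lambda_\ell$.

Let $\mu$ be a probability measure on $[0,\infty]$. Take independent \emph{infectivities} $(I_x)_{x\in\Z^d}$ with law $\mu$, and independent standard exponentials $(\zeta_{x,z})$. The \emph{out-set} of $x$ is
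\begin{equation}\label{E:outset}
\omega_x=\{z\in\supp J:\ \zeta_{x,z}<I_xJ(z)\},
\end{equation}
and the edge $(x,x+z)$ is open if $z\in\omega_x$. The out-sets are i.i.d., and their law depends continuously on $\mu$ in the weak topology. We set
\[
\theta(\mu)=\p_\mu\big(|C(0)|=\infty\big).
\]

\begin{theorem}\label{T:main}
The map $\mu\mapsto\theta(\mu)$ is continuous on the space of probability measures on $[0,\infty]$.
\end{theorem}

Suppose now that the infectious periods are i.i.d.\ copies of a random variable $P\in(0,\infty)$, and that an infectious $x$ contacts $x+z$ at rate $\beta J(z)$. If only the origin is infected initially, then the set of individuals who are ever infected is $C(0)$, with $\mu=\mu_\beta$ the law of $\beta P$. Let $\beta_c=\inf\{\beta:\theta(\mu_\beta)>0\}$. Comparisons with a branching process and with site percolation show that $0<\beta_c<\infty$, see \cite{Kuulasmaa}. Theorem \ref{T:main} therefore has the following consequence.

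\begin{corollary}
For every $d\ge2$ and every law of the infectious period, the critical epidemic dies out: $\theta(\mu_{\beta_c})=0$. The survival probability is continuous in $\beta$ on $(0,\infty)$.
\end{corollary}

The proof also shows that an epidemic which survives in $\Z^d$ survives, with the same $\mu$, in a sufficiently thick two-dimensional slab (Proposition \ref{P:slab}).

\subsection{First hitting times of fields}\label{S:fields}

Consider directed percolation on $V$ with $p(v,w)=1-e^{-b(v,w)}$, where $0\le b(v,w)<\infty$ and $b(v,v)=0$. A \emph{state} is a pair $\sigma=(Z,\vec t\,)$ with $Z\subset V$ and $\vec t\in\R_+^V$. One should think of $Z$ as the vertices already removed, and of $t_w$ as the exposure that $w$ is yet to receive. The coordinates of $\vec t$ in $Z$ play no role.

Let $(\xi_v)_{v\in V}$ be independent standard exponential clocks, and define the field
\[
X_w(\vec\tau)=-\tau_w+\sum_{v\notin Z}b(v,w)1_{[\xi_v<\tau_v]},\qquad w\notin Z,\quad \vec\tau\in\R_+^{V\setminus Z}.
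\]
Let $\vec\tau(\sigma)$ be its first hitting time of the level $-\vec t$, that is, the coordinate-wise minimal solution of $X_w(\vec\tau)=-t_w$, $w\notin Z$. We put
\[
\cC(\sigma)=Z\cup\{w\notin Z:\ \xi_w<\tau_w(\sigma)\}.
\]
When the clock of $w$ rings, the state changes to
\[
\sigma+w:=\big(Z\cup\{w\},\ \vec t+b(w,\cdot)\big),\qquad w\notin Z.
\]
For $w\in Z$ we set $\sigma+w=\sigma$. Note that $\sigma+v+w=\sigma+w+v$. We write $\partial_w$ for the derivative with respect to $t_w$.

\begin{lemma}\label{L:field}
Declare each $w\notin Z$ a \emph{source} with probability $1-e^{-t_w}$, independently of each other and of the edges.
\begin{enumerate}
\item[(i)] The set $\cC(\sigma)\setminus Z$ has the law of the cluster of the sources in the percolation restricted to $V\setminus Z$. For $w\notin Z$, the set $\cC(\sigma+w)\setminus Z$ has the law of this cluster when $w$ is made an additional source.
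\item[(ii)] For any $f:2^V\to\R$, the function $F(\sigma)=\E f(\cC(\sigma))$ is smooth in $\vec t$, and
\begin{equation}\label{E:generator}
\partial_wF(\sigma)=F(\sigma+w)-F(\sigma),\qquad w\in V.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\vec\tau^{\,0}=\vec t$, $C_k=\{v\notin Z:\xi_v<\tau^k_v\}$ and $\vec\tau^{\,k+1}=\vec t+\sum_{v\in C_k}b(v,\cdot)$. This sequence increases, stays below every solution, and is eventually constant. So its limit is $\vec\tau(\sigma)$. The set $C_0$ has the law of the set of sources. By lack of memory, given $C_0,\dots,C_k$, the vertices $w\notin Z\cup C_k$ join $C_{k+1}$ independently, with probabilities $1-\exp(-\sum_{v\in C_k\setminus C_{k-1}}b(v,w))$, where $C_{-1}=\emptyset$. These are the transition probabilities of the breadth-first search from the sources. This proves the first claim of (i). The second follows, since $v$ is a source or an open out-neighbour of $w$ with probability $1-e^{-t_v-b(w,v)}$.

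By (i), $F$ is a polynomial in the variables $e^{-t_v}$. For $w\in Z$ both sides of \eqref{E:generator} vanish. For $w\notin Z$, conditioning on whether $w$ is a source gives $F(\sigma)=(1-e^{-t_w})F(\sigma+w)+e^{-t_w}F_0$, where neither $F(\sigma+w)$ nor $F_0$ depends on $t_w$. Differentiating yields \eqref{E:generator}.
\end{proof}

In particular, $C(S)$ has the law of $\cC(\sigma_S)$, where $\sigma_S=(S,\sum_{v\in S}b(v,\cdot))$. The advantage of the field is that $\sigma_S$ is joined to the trivial state $(S,\vec0)$ by a monotone curve of states.

\subsection{From fields to gluing}

The following is our second main result.

\begin{theorem}\label{T:glue}
Consider directed percolation on a finite set $V$, with arbitrary edge probabilities. Let $S,A,T\subset V$ be non-empty, with $\p(S\nto T)>0$, and suppose that
\[
\lambda:=\min_{a\in A}\p(a\to T\mid S\nto T)>0 .
\]
Then
\begin{equation}\label{E:glue}
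\p(S\nto T)\le\p(S\nto A)^{\lambda/13}.
\end{equation}
\end{theorem}

The epidemic is not an independent model, but it can be approximated by independent models on larger directed graphs. For $U\subset\Z^d$, write $S\to_UT$ if there is an open path from $S$ to $T$ all of whose vertices, except possibly the last one, lie in $U$. This event depends only on $(\omega_x)_{x\in U}$. We say that the epidemic is \emph{frozen on $W$} if the out-sets in $W$ are given deterministic values, while the others keep their law.

\begin{corollary}\label{C:glue}
Consider the epidemic with any $\mu$, frozen on any set. For all finite $U,S,A,T\subset\Z^d$,
\begin{equation}\label{E:glue2}
\p(S\nto_UT)\le 2\max_{a\in A}\p(a\nto_UT)+\p(S\nto_UA)^{1/26},
\end{equation}
where the maximum over the empty set is $0$.
\end{corollary}

Both proofs are given in Section \ref{S:proofglue}.

\subsection{Comments on inequality \eqref{E:glue}}\label{S:comments}

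\subsubsection{The undirected inequality does not extend}
Take four vertices $o,a_1,a_2,z$, and let $A=\{a_1,a_2\}$. Let $p(o,a_i)=p(a_i,z)=1/2$ and $p(a_i,o)=1$, and let all other edge probabilities vanish. Then
\[
\p(o\to z)=\frac7{16}<\frac34\cdot\frac58=\p(o\to A)\,\min_{a\in A}\p(a\to z).
\]
The failure is due to cycles: a path from $a_1$ may return to the part of the graph that was examined on the way to $a_1$.

\subsubsection{The order of the exponent}
On the path $o\to a\to z$, let $p(a,z)=q$ and let $p(o,a)\downarrow0$. Then both $\lambda$ and the ratio $\log\p(o\nto z)/\log\p(o\nto a)$ tend to $q$. So the exponent in \eqref{E:glue} is optimal up to a factor of at most $13$.

\section{Discussion}

\subsection{Past and related work}

The description of the spatial epidemic by a locally dependent random graph is due to Mollison \cite{Mollison} and Kuulasmaa \cite{Kuulasmaa}. Cox and Durrett \cite{CD} analyzed the nearest-neighbour model on $\Z^2$ by planar crossing arguments. Van den Berg, Grimmett and Schinazi \cite{BGS} studied the subcritical phase in all dimensions, and Andjel, Chabot and Saada \cite{ACS} proved a shape theorem in the supercritical phase for $d\ge3$.

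The works closest to ours are that of Kozma and Nitzan \cite{KN} and those which completed their program. The first proofs were machine-generated \cite{Lean,OpenAI}. Further proofs and expositions are given by Blanc-Renaudie \cite{BR}, Gou\'er\'e \cite{Gouere} and in \cite{Expl}. Inequality \eqref{E:KN} is now also known for hypergraphs, and hence for site percolation (see \cite{Expl}), and for the random-cluster model with $q\ge1$ \cite{JLS}. Pei \cite{Pei} applied it to long-range percolation. All these results concern undirected connections. They give extinction at criticality for those epidemics which reduce to undirected models, such as the ones with $\mu$ a point mass or $\mu$ supported on $\{0,\infty\}$. We claim no novelty in those cases, although our proof does not use \eqref{E:KN}.

Several of our ingredients come from elsewhere. Exponential infection thresholds were introduced by Sellke \cite{Sellke}. Minimal solutions for additive fields were studied by Chaumont and Marolleau \cite{CM}. The field of Section \ref{S:fields} is a non-symmetric version of the one in \cite{CKL}, which builds on Limic \cite{Limic}. We take from \cite{CKL} the form of the encoding. They also pass to a monotone curve, but we do not need their particular curve. Lemma \ref{L:dom} is a form of the conditional correlation inequalities of van den Berg and Kahn \cite{BK} and of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}, and we prove it by the Markov chain method of \cite{BHK}.

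Sections \ref{S:prelim} and \ref{S:renorm} follow the plan of \cite{KN}, which in turn goes back to the dynamic renormalization of \cite{BGN,GM}. In particular, Lemmas \ref{L:transfer} and \ref{L:steer} and the stopping rule in Exploration \ref{X:blocks} are directed versions of their constructions. Since \cite{KN} treats independent undirected edges, we give these arguments in full. The main new ingredient is Proposition \ref{P:Phi}.

\subsection{Future work}

We do not know the best constant in \eqref{E:glue}. The symmetry and the finite range of $J$ are used only in the renormalization. It would be interesting to treat epidemics with a drift, and models of unbounded range such as the frog model with death.

The rest of the paper is organized as follows. In Section \ref{S:curve} we prove Theorem \ref{T:glue} and Corollary \ref{C:glue}. In Section \ref{S:prelim} we use them to steer a surviving epidemic through an arbitrary macroscopic domain. In Section \ref{S:renorm} we compare the epidemic with oriented percolation and prove Theorem \ref{T:main}.

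\section{The field along a curve}\label{S:curve}

We keep the setting of Section \ref{S:fields}. For $\vec y\in\R_+^V$ write $y(C)=\sum_{v\in C}y_v$, and define
\[
G(\sigma,\vec y)=\E e^{-y(\cC(\sigma))},\qquad H(\sigma,\vec y)=-\log G(\sigma,\vec y),\qquad u_w(\sigma,\vec y)=\frac{G(\sigma+w,\vec y)}{G(\sigma,\vec y)} .
\]
By Lemma \ref{L:field} we have $0<u_w\le1$ and
\begin{equation}\label{E:dH}
\partial_wH(\sigma,\vec y)=1-u_w(\sigma,\vec y).
\end{equation}

Fix $\vec y$, distinct vertices $a_1,\dots,a_k$, and real numbers $L>0$ and $p\ge1$. For $0\le j\le k$, let $\vec y^{\,j}$ equal $L$ on $\{a_1,\dots,a_j\}$ and $0$ elsewhere. For $1\le j\le k$ put
\[
\Delta_j(\sigma)=H(\sigma,\vec y^{\,j})-H(\sigma,\vec y^{\,j-1})\ge0,\qquad x_j(\sigma)=u_{a_j}(\sigma,\vec y)^p\in(0,1].
\]
Finally, let $\psi(x)=(1-x)^3/4$. This function is decreasing and convex on $[0,1]$.

\begin{proposition}\label{P:Phi}
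For every state $\sigma$,
\[
\Phi(\sigma):=p\,H(\sigma,\vec y)-\sum_{j=1}^k\Delta_j(\sigma)\,\psi(x_j(\sigma))\ \ge\ 0 .
\]
\end{proposition}

The proof is in Section \ref{S:proofPhi}.

\subsection{Preliminary lemmas}

Let $\nu_{\sigma}$ be the law of $\cC(\sigma)$ tilted by $e^{-y(\cdot)}$, that is, $\nu_\sigma(C)=e^{-y(C)}\p(\cC(\sigma)=C)/G(\sigma,\vec y)$. In the next two lemmas $\vec y\in\R_+^V$ is arbitrary.

\begin{lemma}\label{L:dom}
For all $\sigma$ and $w$, the measure $\nu_{\sigma+w}$ stochastically dominates $\nu_\sigma$ with respect to inclusion.
\end{lemma}

\begin{proof}
We may assume that $w\notin Z$. Use the description in Lemma \ref{L:field}(i), and in addition declare each $v\notin Z$ a \emph{sink} independently with probability $1-e^{-y_v}$. Let $\cC$ be the union of $Z$ and the cluster of the sources. Let $\cD$ be the set of vertices from which a sink can be reached in $V\setminus Z$, and let $E$ be the event that no source reaches a sink. Then $\nu_\sigma$ is the law of $\cC$ given $E$.

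The event $E\cap\{\cC=C\}$ depends only on the sources, the edges with tail in $C$, and the sinks in $C$. On this event, every path to a sink avoids $C$. Given this event, $\cD$ is therefore distributed as the set of vertices that reach a sink in a fresh sample on $V\setminus C$. In the same way, given $E\cap\{\cD=D\}$, the set $\cC\setminus Z$ is distributed as the cluster of the sources in a fresh sample on $V\setminus(Z\cup D)$.

Performing these two resamplings in turn defines a Markov chain $C\mapsto D\mapsto C_{\rm new}$ with stationary law $\nu_\sigma$. The chain converges to this law, since at each step $D=\emptyset$ with probability at least $e^{-y(V)}$. Making $w$ a sure source gives the corresponding chain $C'\mapsto D'\mapsto C'_{\rm new}$ for $\nu_{\sigma+w}$, on sets containing $Z\cup\{w\}$.

Run the two chains with the same fresh samples, starting from $Z$ and $Z\cup\{w\}$. If $C\subset C'$ then $D'\subset D$, and hence $C_{\rm new}\subset C'_{\rm new}$. The claim follows by passing to the limit.
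\end{proof}

\begin{lemma}\label{L:mono}
For all $\sigma$, $w$ and $a$:
\begin{enumerate}
\item[(i)] $H(\sigma+w,\vec y)-H(\sigma,\vec y)$ is non-decreasing in each coordinate of $\vec y$;
\item[(ii)] $u_w(\sigma+a,\vec y)\ge u_w(\sigma,\vec y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivative in $y_v$ of the difference in (i) is $\nu_{\sigma+w}(\{C:v\in C\})-\nu_\sigma(\{C:v\in C\})$. This is non-negative by Lemma \ref{L:dom}.

For (ii), let $f(C)=\E e^{-y(C_w)}$, where $C_w$ is the cluster of $w$ in the percolation restricted to $V\setminus C$, and $C_w=\emptyset$ if $w\in C$. The function $f$ is increasing. Conditioning on the cluster of the sources in Lemma \ref{L:field}(i) gives $G(\sigma+w,\vec y)=\E[e^{-y(\cC(\sigma))}f(\cC(\sigma))]$. Hence $u_w(\sigma,\vec y)=\int f\,d\nu_\sigma$ for every state $\sigma$, and Lemma \ref{L:dom} applies again.
\end{proof}

The choice of $\psi$ is explained by the following estimate.

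\begin{lemma}\label{L:calc}
For every $q\in(0,1]$,
\[
\int_0^\infty\max_{x\in[0,1]}\big[e^{-s}\psi(qx)-q\psi(x)\big]\,ds\ \le\ 1-q+q\log q,
\]
and the integrand is non-negative.
\end{lemma}

\begin{proof}
Taking $x=1$ shows that the integrand is non-negative. If $q=1$, both sides vanish. Otherwise put $h=1-q$ and $c=qe^{-s/2}\in(0,1)$. By convexity of the cube,
\[
(1-qx)^3=\big(h+q(1-x)\big)^3\le\frac{h^3}{(1-c)^2}+\frac{q^3(1-x)^3}{c^2}=\frac{h^3}{(1-c)^2}+qe^{s}(1-x)^3 .
\]
After the substitution $r=e^{-s/2}$, the integral is therefore at most
\[
\frac{h^3}4\int_0^\infty\frac{e^{-s}\,ds}{(1-qe^{-s/2})^2}=\frac{h^3}2\int_0^1\frac{r\,dr}{(1-qr)^2}\le\frac{h^3}2\int_0^1\frac{dr}{(1-qr)^2}=\frac{h^2}2 .
\]
On the other hand, $1-q+q\log q=\int_q^1\log(1/r)\,dr\ge\int_q^1(1-r)\,dr=h^2/2$.
\end{proof}

\subsection{Proof of Proposition \ref{P:Phi}}\label{S:proofPhi}

We use induction on the number $|V\setminus Z|$ of time-lines.

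\subsubsection{The base of induction}

Suppose that $Z=V$ or that $\vec t=\vec0$. Then $\cC(\sigma)=Z$, so $\Delta_j=L1_{[a_j\in Z]}$. If $a_j\in Z$, then $x_j=1$ and $\psi(x_j)=0$. Hence
\begin{equation}\label{E:base}
\Phi(\sigma)=p\,y(Z)\ge0\qquad\text{if $Z=V$ or $\vec t=\vec 0$.}
\end{equation}

\subsubsection{Advancing one time-line}

We claim that for every state $\sigma$ and every $w\notin Z$,
\begin{equation}\label{E:key}
\partial_w\Phi(\sigma)\ge q\,\big(\Phi(\sigma+w)-\Phi(\sigma)\big),\qquad\text{where } q=q_w(\sigma):=u_w(\sigma,\vec y)^p .
\end{equation}
In the proof of this claim, quantities with a tilde are evaluated at $\sigma+w$, and those without one at $\sigma$. We treat the three ingredients of $\Phi$ separately.

First, write $H=H(\sigma,\vec y)$ and $u=u_w(\sigma,\vec y)$. By \eqref{E:dH} and since $p\ge1$,
\begin{equation}\label{E:one}
p\,\partial_wH=p(1-u)\ge1-q,\qquad p(\tilde H-H)=-\log q .
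\end{equation}

Second, let $s_j=H(\sigma+w,\vec y^{\,j})-H(\sigma,\vec y^{\,j})$. Lemma \ref{L:mono}(i) gives $0=s_0\le s_1\le\dots\le s_k$. By \eqref{E:dH} we have $\partial_wH(\sigma,\vec y^{\,j})=1-e^{-s_j}$. Therefore
\begin{equation}\label{E:two}
\partial_w\Delta_j=\int_{s_{j-1}}^{s_j}e^{-s}\,ds,\qquad \tilde\Delta_j-\Delta_j=s_j-s_{j-1}.
\end{equation}

Third, let $z_j=u_w(\sigma+a_j,\vec y)$. By Lemma \ref{L:mono}(ii), $u\le z_j\le1$. Since $\sigma+w+a_j=\sigma+a_j+w$,
\begin{equation}\label{E:three}
q\tilde x_j=\Big(\frac{G(\sigma+a_j+w,\vec y)}{G(\sigma,\vec y)}\Big)^p=x_jz_j^p\le x_j .
\end{equation}
Applying \eqref{E:dH} at $\sigma+a_j$ and at $\sigma$, we get
\[
\partial_wx_j=p\,x_j(z_j-u)\ge x_j(z_j^p-u^p)=q(\tilde x_j-x_j).
\]
As $\psi$ is decreasing and convex, it follows that
\begin{equation}\label{E:four}
-\partial_w\psi(x_j)\ge-q\,\psi'(x_j)(\tilde x_j-x_j)\ge q\big(\psi(x_j)-\psi(\tilde x_j)\big).
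\end{equation}

Now put $\Sigma=\sum_j\Delta_j(\psi(x_j)-\psi(\tilde x_j))$. Since $\Delta_j\ge0$, the relations \eqref{E:one}, \eqref{E:two} and \eqref{E:four} yield
\begin{align*}
\partial_w\Phi&\ge1-q+q\Sigma-\sum_j\psi(x_j)\int_{s_{j-1}}^{s_j}e^{-s}\,ds,\\
\tilde\Phi-\Phi&=-\log q+\Sigma-\sum_j(s_j-s_{j-1})\psi(\tilde x_j).
\end{align*}
Subtract $q$ times the second line from the first, and use $\psi(x_j)\le\psi(q\tilde x_j)$, which holds by \eqref{E:three}. The term $\Sigma$ cancels, and we obtain
\[
\partial_w\Phi-q(\tilde\Phi-\Phi)\ge1-q+q\log q-\sum_j\int_{s_{j-1}}^{s_j}\big[e^{-s}\psi(q\tilde x_j)-q\psi(\tilde x_j)\big]\,ds .
\]
The intervals $(s_{j-1},s_j)$ are disjoint subsets of $(0,\infty)$. So the right-hand side is non-negative by Lemma \ref{L:calc}, which proves \eqref{E:key}.

\subsubsection{Induction step}

Let $\sigma=(Z,\vec t\,)$ with $Z\ne V$, and assume that $\Phi\ge0$ at all states with fewer time-lines. Consider the curve $\gamma(r)=(Z,r\vec t\,)$, $r\in[0,1]$, and the function $\phi=\Phi\circ\gamma$. By \eqref{E:key} and the induction hypothesis,
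\[
\phi'(r)=\sum_{w\notin Z}t_w\,\partial_w\Phi(\gamma(r))\ge-c(r)\phi(r),\qquad c(r):=\sum_{w\notin Z}t_w\,q_w(\gamma(r)).
\]
Hence $\phi(r)\exp(\int_0^rc)$ is non-decreasing. Since $\phi(0)\ge0$ by \eqref{E:base}, we conclude that $\Phi(\sigma)=\phi(1)\ge0$. \qed

\subsection{Proofs of Theorem \ref{T:glue} and Corollary \ref{C:glue}}\label{S:proofglue}

\begin{proof}[Proof of Theorem \ref{T:glue}]
Let $p=2/\lambda$ and $A=\{a_1,\dots,a_k\}$, and let $\vec y$ equal $L$ on $T$ and $0$ elsewhere. If all edge probabilities are less than $1$, then Proposition \ref{P:Phi} at the state $\sigma_S$ gives
\[
\Big(\E e^{-L|C(S)\cap T|}\Big)^p\le\Big(\E e^{-L|C(S)\cap A|}\Big)^{\psi(u_L^p)},\qquad u_L:=\max_{a\in A}\frac{\E e^{-L|C(S\cup\{a\})\cap T|}}{\E e^{-L|C(S)\cap T|}} .
\]
For fixed $L$ and $p$, both sides are continuous in the edge probabilities. So the inequality also holds when some of them equal $1$.

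As $L\to\infty$, we have $u_L\to1-\lambda$, and $(1-\lambda)^p\le e^{-2}$. Hence $\p(S\nto T)\le\p(S\nto A)^{\psi(e^{-2})/p}$. It remains to note that $\psi(e^{-2})/p=\lambda(1-e^{-2})^3/8>\lambda/13$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:glue}]
The claim is trivial if one of $S,A,T$ is empty. Consider first directed percolation. If $\p(S\nto T)>2\max_a\p(a\nto T)$, then $\lambda\ge1/2$, and Theorem \ref{T:glue} gives $\p(S\nto T)\le\p(S\nto A)^{1/26}$. So the analogue of \eqref{E:glue2} holds for directed percolation.

Both sides of \eqref{E:glue2} are continuous in $\mu$. We may therefore assume that $\mu$ has finite support $0\le i_1<\dots<i_n<\infty$. Put $i_0=0$. To each $x\in U$ which is not frozen, attach new vertices $x^1,\dots,x^n$, and set
\[
p(x,x^1)=1,\qquad p(x^l,x^{l+1})=\frac{\mu([i_{l+1},\infty))}{\mu([i_l,\infty))},\qquad p(x^l,x+z)=1-e^{-(i_l-i_{l-1})J(z)} .
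\]
The last vertex of this chain reached from $x$ is $x^l$ with probability $\mu(\{i_l\})$. Given this, the sites $x+z$ are reached directly from $\{x^1,\dots,x^l\}$ independently, with probabilities $1-e^{-i_lJ(z)}$. Thus the chain reproduces the law of $\omega_x$.

Give the frozen vertices of $U$ their prescribed edges with probability $1$, and give the sites outside $U$ no outgoing edges. In the resulting finite directed percolation, the relation $\to$ between lattice sites has the same law as $\to_U$.
\end{proof}

\section{Renormalization: preliminaries}\label{S:prelim}

\subsection{Notation}

Distances are taken in the supremum norm. A \emph{box} is a non-empty product of finite intervals of $\Z$, and for a box $B$ we write $B^r=B+\Lambda_r$. For $X\subset\R^d$ let $[X]_N=(NX)\cap\Z^d$. Put
\[
\kappa(\mu)=\min\big\{\p_\mu(\omega_0=\emptyset),\ \p_\mu(\omega_0=\supp J)\big\}.
\]
This is a continuous function of $\mu$, and it is positive unless $\mu$ is the point mass at $0$ or at $\infty$.

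A translate $\Gamma$ of $\Lambda_m$ is \emph{full} if $\omega_x=\supp J$ for all $x\in\Gamma$. Since $J(e_1)>0$, each vertex of a full cube reaches all its other vertices inside the cube. Conditioning a cube to be full can only increase connection probabilities, because the out-sets are independent.

\subsection{Passing from one target to the next}

\begin{lemma}\label{L:full}
For all $m\ge1$, $\kappa>0$ and $\delta\in(0,1)$ there is $M=M(m,\kappa,\delta)$ with the following property. Suppose that $\kappa(\mu)\ge\kappa$ and that $Y\subset\Z^d$ has more than $M$ elements. For $y\in Y$, let $\Gamma_y\ni y$ be a translate of $\Lambda_m$, and let $F_y$ be an event with $\p(F_y\mid\Gamma_y\text{ full})\le\rho$. Then, with probability at least
\[
1-\delta-(1+\log(1/\delta))\rho,
\]
there is $y\in Y$ such that $\Gamma_y$ is full and $F_y$ does not occur.
\end{lemma}

\begin{proof}
A cube is full with some probability $\pi\ge\pi_0:=\kappa^{(2m+1)^d}$. Let $g=\log(1/\delta)$, $k=\lceil g/\pi\rceil$ and $M=\lceil g/\pi_0\rceil(8m+1)^d$. Choose greedily $k$ points of $Y$ at mutual distances greater than $4m$. Their cubes are disjoint, so the probability that none is full is $(1-\pi)^k\le\delta$. The probability that $\{\Gamma_y\text{ full}\}\cap F_y$ occurs for one of these points is at most $k\pi\rho\le(1+g)\rho$.
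\end{proof}

The next lemma is the only place where gluing is used. It is important that $\delta$ depends neither on $m$ nor on the geometry.

\begin{lemma}\label{L:transfer}
For every $\eps\in(0,1)$ there is $\delta=\delta(\eps)\in(0,\eps)$, and for all $m\ge1$ and $\kappa>0$ there is $R_0=R_0(\eps,m,\kappa)\ge m+\ell$, such that the following holds for $R\ge R_0$.

Consider the epidemic with $\kappa(\mu)\ge\kappa$, frozen on $W$. Let $U,S,T$ be finite, let $D\subset U\setminus W$, and let $B$ be a box with $B^R\subset D\setminus S$. If
\[
\p(S\to_UB)\ge1-\delta\qquad\text{and}\qquad\p(x+\Lambda_m\to_DT)\ge1-\delta\quad\text{for all }x\in B^R,
\]
then $\p(S\to_UT)\ge1-\eps$.
\end{lemma}

\begin{proof}
Put $\delta_1=3\delta+(1+\log(1/\delta))\sqrt\delta$, and choose $\delta<\eps$ so small that $2\sqrt\delta+\delta_1^{1/26}\le\eps$. Let $M=M(m,\kappa,\delta)$, $n=\lceil\kappa^{-M}/\delta\rceil$ and $R_0=m+n\ell$.

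We first find a box that the epidemic enters at many points. For $r\le R$, let
\[
Y_r=\{y\in B^r:\ S\to_{U\setminus B^r}y\}.
\]
This set is independent of the out-sets in $B^r$. It is non-empty if and only if $S\to_UB^r$. For $r\ge\ell$ it is disjoint from $B^{r-\ell}$, because $S\cap B^r=\emptyset$ and edges have length at most $\ell$. If all the vertices of $Y_r$ have empty out-sets, then no path continues after entering $B^r$, and so $Y_{r-\ell}=\emptyset$. Hence
\begin{equation}\label{E:contacts}
\kappa^M\,\p(1\le|Y_r|\le M)\le\p(Y_r\ne\emptyset)-\p(Y_{r-\ell}\ne\emptyset).
\end{equation}
Summing over $r=m+\ell,\dots,m+n\ell$, we find a deterministic $r$ in this range with $\p(1\le|Y_r|\le M)\le\delta$. For this $r$ we have $\p(|Y_r|\le M)\le2\delta$.

Let $\mathcal F$ be the $\sigma$-field generated by the out-sets in $B^r$, and define the $\mathcal F$-measurable set
\[
A=\{a\in B^r:\ \p(a\nto_UT\mid\mathcal F)\le\sqrt\delta\}.
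\]
For each $y\in B^r$ fix a translate $\Gamma_y$ of $\Lambda_m$ with $y\in\Gamma_y\subset B^r$. If $\Gamma_y$ is full and $\Gamma_y\to_DT$, then $y\to_UT$. So $\p(y\nto_UT\mid\Gamma_y\text{ full})\le\delta$. The event that $\Gamma_y$ is full belongs to $\mathcal F$, and Markov's inequality gives
\[
\p(y\notin A\mid\Gamma_y\text{ full})\le\sqrt\delta .
\]
Since $Y_r$ is independent of $\mathcal F$, we can condition on $Y_r$ and apply Lemma \ref{L:full} with $F_y=\{y\notin A\}$. This gives $\p(S\nto_UA)\le\p(Y_r\cap A=\emptyset)\le\delta_1$.

Given $\mathcal F$, the set $A$ is deterministic and the epidemic is frozen on $W\cup B^r$. Corollary \ref{C:glue} and Jensen's inequality now yield
\[
\p(S\nto_UT)\le2\sqrt\delta+\E\big[\p(S\nto_UA\mid\mathcal F)^{1/26}\big]\le2\sqrt\delta+\delta_1^{1/26}\le\eps. \qedhere
\]
\end{proof}

\subsection{Steering through a domain}

\begin{lemma}\label{L:steer}
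Suppose that $\theta(\mu)>0$ and $\kappa(\mu)>0$. Let $\Omega\subset\R^d$ be bounded, open and connected. Let $X\subset\Omega$ be compact, let $O\subset\Omega$ be open and non-empty, and let $\eta\in(0,1)$. Then there is $m$ such that, for all sufficiently large $N$,
\[
\p_\mu\big(x+\Lambda_m\to_{[\Omega]_N}[O]_N\big)>1-\eta\qquad\text{for all }x\in[X]_N .
\]
\end{lemma}

\begin{proof}
We begin by choosing a route. Fix $o\in O$ and a compact connected set $X'\subset\Omega$ containing $X\cup\{o\}$. Take $\rho>0$ such that $6\rho$ is less than the distance from $X'$ to $\Omega^c$ and the distance from $o$ to $O^c$. Put $n=\lfloor\rho N\rfloor$ and $D=[\Omega]_N$.

For $x\in[X]_N$, consider the closed cubes of side $n$, centred at points of $x+n\Z^d$, which meet $NX'$. Their number is bounded uniformly in $x$ and in large $N$, and their union is connected. We follow a chain of touching cubes from $x$ to $No$, and replace each diagonal step by at most $d$ steps along the axes. This gives points $x=x_0,x_1,\dots,x_k$, with $k$ at most a constant $k_0$, such that
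\[
x_{i+1}-x_i\in\{\pm ne_1,\dots,\pm ne_d\},\qquad x_i+\Lambda_{4n}\subset D,\qquad x_k+\Lambda_{4n}\subset[O]_N .
\]
Define $\eta_{k_0}=\eta/2$ and $\eta_i=\delta(\eta_{i+1})$ for $0\le i<k_0$, with $\delta(\cdot)$ as in Lemma \ref{L:transfer}.

Next we choose $m$. Let
\[
F=\{z\in\Z^d:\ n<z_1\le n+\ell,\ \ 0\le z_j\le n+\ell\text{ for }j\ge2\}.
\]
The $d2^d$ images of $F$ under the symmetries of the cube cover $\Lambda_{n+\ell}\setminus\Lambda_n$. So if $n\ge m$ and $C(\Lambda_m)$ is infinite, then $\Lambda_m\to_{\Lambda_n}F'$ for one of these images $F'$. These events have equal probabilities. By \eqref{E:outset}, they are increasing in the independent variables $I_x$ and $-\zeta_{x,z}$. Harris' inequality \cite{Harris}, applied to their complements, gives for every image $F'$
\[
\p(\Lambda_m\nto_{\Lambda_n}F')\le\p(|C(\Lambda_m)|<\infty)^{1/(d2^d)} .
\]
Since $\theta(\mu)>0$, ergodicity implies that some vertex has an infinite cluster almost surely. We can thus fix $m$, independently of $N$, so that the right-hand side is at most $\eta_0$.

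Let $R=\max_iR_0(\eta_i,m,\kappa(\mu))$, and take $N$ so large that $n\ge3R(k_0+1)$. Put $B_i=x_i+\Lambda_{n+3Ri}$. Given $i<k$ and $z\in B_i^{2R}$, choose the image $F'$ which lies in the direction of $x_{i+1}-x_i$, and whose other coordinates have signs opposite to those of $z-x_i$. Since $R\ge\ell$, we have $z+F'\subset B_{i+1}$. Also $z+\Lambda_n\subset x_i+\Lambda_{4n}\subset D$. Therefore
\begin{equation}\label{E:step}
\p(z+\Lambda_m\to_DB_{i+1})\ge1-\eta_0\qquad\text{for all }z\in B_i^{2R}.
\end{equation}

We now show by induction that $\p(x+\Lambda_m\to_DB_i)\ge1-\eta_i$ for $i\le k$. This is clear for $i=0$. Suppose that it holds for some $i<k$. If $x\in B_i^{2R}$, then \eqref{E:step} gives the claim for $i+1$ directly. Otherwise $x+\Lambda_m$ is disjoint from $B_i^R$, and the claim follows from \eqref{E:step} and Lemma \ref{L:transfer} with $U=D$ and $W=\emptyset$. Since $B_k\subset[O]_N$ and $\eta_k<\eta$, the proof is complete.
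\end{proof}

\section{Renormalization: exploration and continuity}\label{S:renorm}

We write $S\to_U\infty$ if $S\to_Uy$ for infinitely many $y$.

\begin{proposition}\label{P:slab}
Suppose that $\theta(\mu)>0$ and $\kappa(\mu)>0$, and let $\alpha\in(0,1)$. There are an integer $L$ and a neighbourhood $\cV$ of $\mu$ such that, with $\mathbb S=[-L,\infty)^2\times[-L,L]^{d-2}$,
\[
\p_{\mu'}(\Lambda_L\to_{\mathbb S}\infty)\ge1-\alpha\qquad\text{for all }\mu'\in\cV .
\]
\end{proposition}

\subsection{Blocks and parameters}

In independent oriented site percolation on $\Z_+^2$, the probability of an infinite open path from the origin tends to $1$ as the density tends to $1$, see \cite{Durrett}. Fix $\eps\in(0,1/4)$ so that this probability is at least $1-\alpha$ at density $1-4\eps$. Let $\delta=\delta(\eps)$, and fix $K\ge2$ with $(1-\delta)^{K-1}\le\eps$.

Let $Q=[-3,3)^d$. For $i\in\{1,2\}$ and $1\le j\le K$, define a \emph{corridor} and its \emph{layers} by
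\[
P_i=\{x:\ 2<x_i<4,\ |x_l|<1\text{ for }l\ne i\},\qquad P_{i,j}=\Big\{x\in P_i:\ \frac{j-1}K\le x_i-3<\frac jK\Big\}.
\]
The layers $P_{i,j}$ lie in the neighbouring block $Q+6e_i$. Thus $Q$ itself contains two families of \emph{incoming layers} $P^-_{i,j}=P_{i,j}-6e_i$, and these two families are at distance $1$ from each other.

For $i,k\in\{1,2\}$ and $0\le j\le K-2$, we define three sets.
\begin{itemize}
\item $\Omega_{k,j,i}$ is obtained from $(-3,3)^d\cup P_i$ by removing the closures of $P^-_{k,1},\dots,P^-_{k,j}$ and the closures of all incoming layers of the other family. It is open and connected.
\item $X_{k,j}$ is the union of $\{0\}$ and the closed $\frac1{2K}$-neighbourhood of $P^-_{k,j+2}$. It is a compact subset of $\Omega_{k,j,i}$.
\item $O_i$ is the interior of $P_{i,K}$.
\end{itemize}
Apply Lemma \ref{L:steer} with $\eta=\delta$ to each of these finitely many triples, and let $m$ be the largest of the resulting values. Let $R=R_0(\eps,m,\kappa(\mu)/2)$. Then fix an integer $N\ge2KR$ so large that
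\begin{equation}\label{E:criterion}
\p_{\mu'}\big(x+\Lambda_m\to_{[\Omega_{k,j,i}]_N}[O_i]_N\big)>1-\delta\qquad\text{for all }i,k,j\text{ and }x\in[X_{k,j}]_N
\end{equation}
holds for $\mu'=\mu$.

Condition \eqref{E:criterion} consists of finitely many strict inequalities, each involving finitely many out-sets. So there is a neighbourhood $\cV$ of $\mu$ on which \eqref{E:criterion} holds and $\kappa(\mu')\ge\kappa(\mu)/2$. In the next two subsections we work under $\p=\p_{\mu'}$ for some $\mu'\in\cV$.

\subsection{The exploration}

We identify $\Z_+^2$ with $\Z_+^2\times\{0\}^{d-2}$. For $v\in\Z_+^2$ and $X\subset\R^d$, write $X(v)=6Nv+[X]_N$. Let $S=\Lambda_m\subset Q(0)$. To \emph{reveal} a set means to look at the out-sets of its vertices.

\begin{exploration}\label{X:blocks}
Initially nothing is revealed, and only the site $0$ is \emph{active}. Go through the sites $v\in\Z_+^2$ in order of increasing $v_1+v_2$, breaking ties lexicographically. Skip $v$ if it is not active. Otherwise let $W$ be the set revealed so far, and do the following.
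\begin{enumerate}
\item[(E1)] \textbf{The block.} Reveal $Q(v)$.
\item[(E2)] \textbf{The corridors.} For $i=1,2$ put
\[
W_{i,j}=W\cup Q(v)\cup P_{i,1}(v)\cup\dots\cup P_{i,j}(v),\qquad 0\le j\le K,
\]
and
\[
E_{i,j}=\{S\to_{W_{i,j}}P_{i,j+1}(v)\},\qquad 0\le j\le K-1 .
\]
For $j=0,1,\dots,K-2$ in turn, reveal $W_{i,j}$ and test whether
\begin{equation}\label{E:test}
\p\big(E_{i,j+1}\mid(\omega_x)_{x\in W_{i,j}}\big)\ge1-\delta .
\end{equation}
At the first $j$ for which this holds, stop revealing this corridor, and call the pair $(v,v+e_i)$ \emph{open with index $j$}.
\item[(E3)] \textbf{Update.} Make $v+e_i$ active if $(v,v+e_i)$ is open. Call $v$ \emph{good} if both pairs are open.
\end{enumerate}
\end{exploration}

Each decision depends only on what has been revealed. At any stage, the conditional law of the configuration is therefore that of the epidemic frozen on the revealed set. The probability in \eqref{E:test} is understood in the same way, with the epidemic frozen on $W_{i,j}$.

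When $v$ is treated, the block $Q(v+e_i)$ has not yet been revealed, except possibly for incoming layers of the other family. Since $N/K>\ell$, the only vertices of $W_{i,j+1}$ within distance $\ell$ of $P_{i,j+2}(v)$ are those of $P_{i,j+1}(v)$. Cutting a path at its first vertex in the latter layer shows that
\begin{equation}\label{E:nested}
E_{i,j+1}\subset E_{i,j},\qquad 0\le j\le K-2 .
\end{equation}

\begin{lemma}\label{L:good}
Given the exploration before an active site $v$ is treated, $v$ is good with probability at least $1-4\eps$.
\end{lemma}

\begin{proof}
All probabilities in this proof are conditional on that history, so the epidemic is frozen on $W$. Fix $i$ and put $U=W_{i,K}$. We first show that
\begin{equation}\label{E:reach}
\p(S\to_UO_i(v))\ge1-\eps .
\end{equation}
For $v=0$ this follows from \eqref{E:criterion} with $x=0$.

If $v\ne0$, then some pair $(v-e_k,v)$ is open, with index $j$, say. Let $B=P^-_{k,j+2}(v)$ and $D=\Omega_{k,j,i}(v)$. The event that passed the test \eqref{E:test} for this pair depends only on the out-sets used in that test and on those in $P^-_{k,j+1}(v)$. That layer is still unrevealed, so the event still has conditional probability at least $1-\delta$. It implies $S\to_UB$. Furthermore, $D\subset U\setminus W$ by construction, and $B^R\subset X_{k,j}(v)\subset D\setminus S$ because $N\ge2KR$. So \eqref{E:reach} follows from \eqref{E:criterion} and Lemma \ref{L:transfer}.

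The event in \eqref{E:reach} implies $E_{i,K-1}$, as we see by cutting the path when it first enters $P_{i,K}(v)$. Let $A_j$ be the event that $E_{i,j+1}$ occurs and that the tests with indices $0,\dots,j$ all fail. Then $\p(A_0)\le1-\delta$. For $j\ge1$, we have $A_j\subset A_{j-1}$ by \eqref{E:nested}. Both $A_{j-1}$ and the outcome of the $j$th test are determined by the out-sets in $W_{i,j}$. Conditioning on these gives $\p(A_j)\le(1-\delta)\p(A_{j-1})$.

Consequently, the probability that $(v,v+e_i)$ is not open is at most
\[
\p(E_{i,K-1}^c)+\p(A_{K-2})\le\eps+(1-\delta)^{K-1}\le2\eps .
\]
A union bound over $i=1,2$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{P:slab}}

By Lemma \ref{L:good}, we can couple the exploration, site by site, with independent site percolation of density $1-4\eps$, so that every active site which is open in the percolation is good. A good site activates both its successors. Hence there are infinitely many active sites with probability at least $1-\alpha$.

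If $(v,v+e_i)$ is open with index $j$, then $E_{i,j+1}$ has positive probability given the out-sets in $W_{i,j}$. These out-sets determine $E_{i,j}$, so \eqref{E:nested} shows that $E_{i,j}$ occurs. Thus $S$ reaches the block of every active site, through revealed vertices. All revealed vertices lie in $\mathbb S$ if we take $L=3N$, and $S\subset\Lambda_L$. \qed

\subsection{Proof of Theorem \ref{T:main}}

The function $\theta$ is the infimum over $n$ of the continuous functions $\mu\mapsto\p_\mu(0\to_{\Lambda_n}\Lambda_n^c)$, so it is upper semi-continuous. It remains to prove lower semi-continuity at each $\mu$ with $\theta(\mu)>0$.

If $\mu$ is the point mass at $\infty$, then $\p_{\mu'}(\omega_0=\supp J)\to1$ as $\mu'\to\mu$. Comparison with oriented site percolation gives $\theta(\mu')\to1$.

Otherwise $\kappa(\mu)>0$. Fix $\alpha\in(0,1)$, and take $L$ and $\cV$ from Proposition \ref{P:slab}, with $\kappa\ge\kappa(\mu)/2$ on $\cV$. Let $M=M(L,\kappa(\mu)/2,\alpha)$ be as in Lemma \ref{L:full}, and put
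\[
Y_n=\{y\notin\Lambda_n:\ 0\to_{\Lambda_n}y\}.
\]
If all vertices of $Y_n$ have empty out-sets, then $Y_{n+\ell}=\emptyset$. As in \eqref{E:contacts},
\[
\kappa(\mu)^M\,\p_\mu(1\le|Y_n|\le M)\le\p_\mu(Y_n\ne\emptyset)-\p_\mu(Y_{n+\ell}\ne\emptyset),
\]
and the right-hand side tends to $0$ as $n\to\infty$. So we can fix $n$ with $\p_\mu(|Y_n|>M)>\theta(\mu)-\alpha$. After shrinking $\cV$, the same bound holds under $\p_{\mu'}$ for all $\mu'\in\cV$.

Each $y\notin\Lambda_n$ satisfies $y\cdot e>n$ for some $e\in\{\pm e_1,\dots,\pm e_d\}$. The cube $\Gamma_y=y+Le+\Lambda_L$ contains $y$. It lies in the half-space $\mathbb H_y=\{x:x\cdot e\ge y\cdot e\}$, which is disjoint from $\Lambda_n$. By Proposition \ref{P:slab} and symmetry, the event $F_y=\{\Gamma_y\nto_{\mathbb H_y}\infty\}$ satisfies $\p_{\mu'}(F_y\mid\Gamma_y\text{ full})\le\alpha$.

The set $Y_n$ is independent of the out-sets outside $\Lambda_n$. If for some $y\in Y_n$ the cube $\Gamma_y$ is full and $F_y$ does not occur, then $C(0)$ is infinite. Conditioning on $Y_n$ and applying Lemma \ref{L:full}, we obtain
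\[
\theta(\mu')\ge\theta(\mu)-2\alpha-(1+\log(1/\alpha))\alpha\qquad\text{for all }\mu'\in\cV .
\]
Since $\alpha$ is arbitrary, $\theta$ is lower semi-continuous at $\mu$. \qed

\end{document}
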